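# Complementing unambiguous automata needs $2^{\Omega(\sqrt n)}$ states, and is impossible with clocks or ordered data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct unambiguous finite automata with $n$ states whose complements require $2^{\Omega(\sqrt n)}$ states, even nondeterministically. The best previous lower bounds were quasi-polynomial. The construction also gives an unambiguous timed automaton whose complement is not a timed regular language, and a similar register automaton over $(\mathbb Q,<)$. We further prove a tight $2^{\Omega(n)}$ bound for separating two disjoint nondeterministic automata by an unambiguous one, and a $2^{\Omega(n^{1/4})}$ bound for the union of two unambiguous automata. All proofs are elementary and self-contained.

## 1. Introduction

Iosif and Xu [10] start from the *complement closure problem*. Timed automata and register automata are not closed under complement, so inclusion cannot be reduced to emptiness inside these classes. Their remedy is alternation, which restores complementation but makes emptiness undecidable.

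The main candidate for a cheaper remedy has been *unambiguity*: every word has at most one accepting run. Unambiguous register automata have decidable inclusion [12], and their equivalence is decidable even over ordered data [3]. Whether unambiguous automata can be complemented cheaply has remained a basic question, already over finite alphabets.

We write NFA and UFA for nondeterministic and unambiguous finite automata. Several initial states are allowed, and logarithms are to base 2.

### Previous results

Colcombet [4] conjectured that UFAs can be complemented with polynomial blow-up. Raskin [14] refuted this with the lower bound $n^{(\log\log\log n)^{\Omega(1)}}$. Göös, Kiefer and Yuan [7] improved it to $n^{\tilde\Omega(\log n)}$, and Pabbaraju [13] recently made the underlying communication bound optimal. By Yannakakis's upper bound [16], arguments that cut the input in two cannot go beyond $n^{O(\log n)}$.

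The best upper bound is $\sqrt{n+1}\,2^{n/2}$, due to Indzhev and Kiefer [9], improving on [11]. The gap between quasi-polynomial and exponential is posed as an open problem in [7], which reports that a Dagstuhl seminar [5] highlighted it as one of the foremost challenges of the area.

For register automata, Colcombet conjectured that any two disjoint languages can be separated by an unambiguous automaton [4, 15]. Closure of unambiguous register automata under complement has also been conjectured [8, §6.2]. I know of no earlier counterexample to either statement for ordered data or for time.

### New results

| Task | Lower bound in [7] | This paper | Upper bound |
|---|---|---|---|
| NFA for the complement of a UFA | $n^{\tilde\Omega(\log n)}$ | $2^{\Omega(\sqrt n)}$ | $2^{O(n)}$ |
| UFA separating two disjoint NFAs | $n^{\Omega(\log n)}$ | $2^{\Omega(n)}$ | $2^n$ |
| UFA for the union of two UFAs | $n^{\tilde\Omega(\log n)}$ | $2^{\Omega(n^{1/4})}$ | $2^{O(n)}$ |

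The first three theorems hold for every $k\ge1$, over alphabets of size $O(k^2)$.

**Theorem 1 (Complement).** There is a UFA $\mathcal U_k$ with $144k^2+16k$ states such that every NFA for the complement of its language has at least $2^k$ states. The only nondeterminism in $\mathcal U_k$ is the choice of the initial state.

**Theorem 2 (Separation).** There are two NFAs with $8k+2$ states each and disjoint languages $L_A,L_B$ such that every UFA accepting all of $L_A$ and nothing in $L_B$ has at least $\sqrt{2^k-1}$ states.

**Theorem 3 (Union).** There are two UFAs with $O(k^2)$ states such that every UFA for the union of their languages has at least $2^{\sqrt k-1}$ states.

Over a fixed alphabet the bounds in the table hold with $n/\log n$ in place of $n$ (Section 7). In particular, complementing binary UFAs requires $2^{\Omega(\sqrt{n/\log n})}$ states.

**Theorem 4 (Time and data).** The following hold for timed automata, and also for register automata over $(\mathbb Q,<)$.

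(a) Some unambiguous automaton has a complement that no nondeterministic automaton recognizes.

(b) Some two nondeterministic automata have disjoint languages that no unambiguous automaton separates.

Thus, to complement even unambiguous timed automata, one must leave the nondeterministic model, as [10] does.

### Idea of the proof

We design a *duel* between two runs, $A$ and $B$. No input lets both survive it. Yet a small NFA cannot certify that $A$ dies, and cannot certify that $B$ dies. Our automaton starts many runs and enters them one at a time into a duel with the current survivor. At most one run survives, which gives unambiguity, but a small NFA cannot certify that all of them die.

The duel is a recursive word of depth about $2k$. The proof modifies it in up to exponentially many places, which is how it escapes the two-party barrier.

Passing from two exclusive conditions that are both hard to refute to one unambiguous condition is an idea from query complexity [2]. The compatibility relation below plays the role of the graph of simultaneously reachable states in [9].

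## 2. The automaton

We define an automaton $\mathcal U(D)$ for every linearly ordered set $D$.

### States

A state consists of a *mode* and a *tag* $\tau\in D$. For $\sigma\in\{A,B\}$, the modes are:

* *sleeping* modes $Z(v)$, with $v\in D$;
* *active* modes $\sigma^{\rm in}$ and $\sigma^{\rm out}$;
* *parked* modes $\sigma[\ell,p,\beta]$, with *level* $\ell\in D$, *phase* $p\in\{1,2\}$ and *bit* $\beta\in\{0,1\}$.

Active and parked states are *awake*, and $\sigma$ is their *side*. Active states have level $\infty$, larger than every element of $D$.

The initial states are $Z(v)$ with tag $v$, for $v\in D$. The final states are those with mode $A^{\rm out}$ or $B^{\rm out}$. For finite $D$ there are $9|D|^2+4|D|$ states.

### Letters

Each letter acts as a partial function on states. All parameters range over $D$. Three kinds of letters act as permutations, fixing all states not mentioned:

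* $\mathsf{flip}(\ell)$ toggles the bit of every parked state of level $\ell$.
* $\mathsf{swap}(i,j)$ exchanges the tags $i$ and $j$ in active states.
* $\mathsf{turn}(v,i,j)$ exchanges the tags $i$ and $j$ in states of mode $Z(v)$.

The remaining letters keep the tag and change the mode.

| Letter | On side $A$ | On side $B$ |
|---|---|---|
| $\mathsf{call}(\ell,c)$, tag $\le c$ | $A^{\rm in}\to A[\ell,1,0]$ | $B^{\rm in}\to B[\ell,1,0]$ |
| $\mathsf{call}(\ell,c)$, tag $>c$ | $A^{\rm in}\to A^{\rm in}$ | $B^{\rm in}\to B^{\rm in}$ |
| $\mathsf{switch}(\ell)$ | $A[\ell,1,1]\to A[\ell,2,0]$ and $A^{\rm out}\to A^{\rm in}$ | $B[\ell,1,0]\to B^{\rm in}$ and $B^{\rm out}\to B[\ell,2,0]$ |
| $\mathsf{return}(\ell)$ | $A[\ell,2,0]\to A^{\rm out}$ and $A^{\rm out}\to A^{\rm out}$ | $B[\ell,2,1]\to B^{\rm out}$ and $B^{\rm out}\to B^{\rm out}$ |
| $\mathsf{keep}_A$ | $A^{\rm in}\to A^{\rm out}$ | none |
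| $\mathsf{keep}_B$ | none | $B^{\rm in}\to B^{\rm out}$ |
| $\mathsf{wake}(v)$ | $A^{\rm out}\to A^{\rm in}$ | $B^{\rm out}\to A^{\rm in}$ |

In addition:

* $\mathsf{wake}(v)$ sends $Z(v)$ to $B^{\rm in}$. With this exception, the letters in the table fix all sleeping states.
* $\mathsf{call}(\ell,c)$, $\mathsf{switch}(\ell)$ and $\mathsf{return}(\ell)$ fix all parked states of level $<\ell$.
* $\mathsf{keep}_A$ and $\mathsf{keep}_B$ fix all parked states.

All other transitions are undefined. A run that meets one *dies*.

### Unambiguity

Define a symmetric relation on states, called *compatibility*. It ignores tags.

1. $Z(v)$ is compatible with every awake state. It is compatible with $Z(v')$ iff $v\ne v'$.
2. Awake states on the same side are incompatible.
3. For awake states on opposite sides:
   * if both are active, they are compatible iff they are $A^{\rm in}$ and $B^{\rm in}$;
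   * if their levels differ, they are compatible iff the one with the smaller level has phase 1;
   * if both are parked at the same level, they are compatible iff they have the same phase and the same bit.

**Lemma 5.** If a letter is defined on two compatible states, then their images are compatible. Consequently $\mathcal U(D)$ is unambiguous.

*Proof.* The letters $\mathsf{swap}$ and $\mathsf{turn}$ change only tags. The letter $\mathsf{flip}(\ell)$ preserves equality of bits within each level.

Consider $\mathsf{wake}(v)$. A compatible pair containing some $Z(v')$ with $v'\ne v$ stays compatible by rule 1. Every other compatible pair in its domain consists of $Z(v)$ and an out-state. Its image is $B^{\rm in},A^{\rm in}$, which is compatible.

The other letters fix sleeping states and keep awake states on their side. So we need only consider awake pairs on opposite sides.

A $\mathsf{keep}$ letter fixes parked states and preserves levels. It could therefore only affect a pair of active states, but it is defined on the active states of just one side.

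The letters $\mathsf{call}(\ell,c)$, $\mathsf{switch}(\ell)$ and $\mathsf{return}(\ell)$ fix the states of level $<\ell$ and send levels $\ge\ell$ to levels $\ge\ell$. So a compatible pair with a member of level $<\ell$ stays compatible. It remains to check pairs of entries in the table.

* For $\mathsf{call}$, each of $A^{\rm in},A[\ell,1,0]$ is compatible with each of $B^{\rm in},B[\ell,1,0]$.
* For $\mathsf{switch}$, the compatible source pairs are $(A[\ell,1,1],B^{\rm out})$ and $(A^{\rm out},B[\ell,1,0])$. Their images are $(A[\ell,2,0],B[\ell,2,0])$ and $(A^{\rm in},B^{\rm in})$, both compatible.
* For $\mathsf{return}$, none of the four source pairs is compatible.

Finally, two different runs on a word start in different initial states, and these are compatible. The runs therefore end in compatible states. No two final states, equal or not, are compatible, so the runs cannot both accept. ∎

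Write $[d]=\{1,\dots,d\}$. Let $\mathcal U_k$ be $\mathcal U([4k])$, restricted to the alphabet $\Sigma_k$ in which $\mathsf{call}$ always has $c=2k$, and $\mathsf{swap}$ and $\mathsf{turn}$ always have $j=i+1$. We abbreviate $\mathsf{call}(\ell,2k)$ to $\mathsf{call}(\ell)$. Tags $\le 2k$ are *low*, and the others are *high*.

## 3. A small NFA cannot track a large group

The next lemma uses the standard observation that the loops at a state define a subgroup.

**Lemma 6.** Let $\varphi:\Gamma^*\to G$ be a morphism onto a finite group, and let $m\ge1$. There is a word $z\in\Gamma^*$ with $\varphi(z)=1$ and the following property. For every path $p\xrightarrow{z}q$ in an NFA with at most $m$ states, there is a subgroup $H\le G$ of index at most $m$ such that every $h\in H$ has a word $z_h\in\Gamma^*$ with
$$\varphi(z_h)=h\qquad\text{and}\qquad p\xrightarrow{z_h}q .$$

*Proof.* Since $\varphi$ is onto, there is a word $y$ with $\varphi(y)=1$ whose prefixes take all values in $G$. Put $z=y^m$. By the pigeonhole principle, the path factors as
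$$p\xrightarrow{y^i}r\xrightarrow{y^j}r\xrightarrow{y^{m-i-j}}q\qquad\text{with } j\ge1 .$$
Let $H=\{\varphi(u): u\in\Gamma^*,\ r\xrightarrow{u}r\}$. This is a submonoid of a finite group, hence a subgroup. If the loop $u$ has value $h$, take $z_h=y^iuy^{m-i-j}$.

To bound the index, choose for each $g\in G$ a factorization $y^j=u_gv_g$ with $\varphi(u_g)=g$. Then $\varphi(v_g)=g^{-1}$. Let $r_g$ be the state of the displayed loop after $u_g$. If $r_g=r_{g'}$, then $u_gv_{g'}$ labels a loop at $r$, so $Hg=Hg'$. Hence $H$ has at most $m$ cosets. ∎

We call $z$ a *block*, and we always take $z_1=z$. A word *flips* $\ell$ if it contains $\mathsf{flip}(\ell)$ an odd number of times.

Fix $m<2^k$. We use three kinds of blocks. In each case a word over $\Gamma$ acts on $\mathcal U_k$ through its value in $G$, so the block itself acts as the identity. For each kind we record a property of every subgroup $H$ of index at most $m$.

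**The block $F_J$**, for a set $J$ of $k$ levels. Its letters are $\mathsf{flip}(\ell)$ for $\ell\in J$, and $G=\mathbb Z_2^J$.

> **(F)** $H$ is nontrivial. Hence some $z_h$ flips a level in $J$.

This holds because $|G|=2^k>m$.

**The block $S$.** Its letters are the $\mathsf{swap}(i,i+1)$, and $G=\mathrm{Sym}([4k])$.

> **(S)** If $Y\subseteq[4k]$ has at least $k$ elements, then the union $Y'$ of its images under $H$ contains at least $k$ low tags and at least $k$ high tags.

Indeed, $H$ stabilizes $Y'$, so $m\ge\binom{4k}{|Y'|}$. For $k\le|Y'|\le3k$ this is at least $\binom{4k}{k}\ge4^k$. Therefore $|Y'|>3k$, which gives (S).

**The block $T$.** Its letters are the $\mathsf{turn}(v,i,i+1)$ with $v\in[k]$, and $G=\mathrm{Sym}([4k])^k$.

> **(T)** For some $v\in[k]$, the $v$-th coordinates of the elements of $H$ send the tag $v$ to every tag.

Otherwise $H$ would stabilize a nonempty proper subset of $[4k]$ in each coordinate, and its index would be at least $(4k)^k$.

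## 4. Proof of Theorem 1

Suppose that an NFA $\mathcal C$ with $m<2^k$ states recognizes $\Sigma_k^*\setminus L(\mathcal U_k)$. We build a word rejected by $\mathcal U_k$ and then modify it into a word accepted by both automata.

### The duel

Consider the following finite binary tree of strings $s\in\{1,2\}^*$, rooted at the empty string. A node is *inner* if it has fewer than $k$ ones and fewer than $k$ twos. Its children are then $s1$ and $s2$. There are two kinds of leaves:

* A leaf with $k$ ones is *fatal for $A$*. Let $J(s)$ be the set of positions of its ones.
* A leaf with $k$ twos is *fatal for $B$*. Let $J(s)$ be the set of positions of its twos.

Positions start at 1, so $J(s)\subseteq\{1,\dots,|s|\}\subseteq[2k]$. Define
$$
W_s=\begin{cases}
F_{J(s)}\ \mathsf{keep}_B & \text{if $s$ is fatal for $A$,}\\
F_{J(s)}\ \mathsf{keep}_A & \text{if $s$ is fatal for $B$,}\\
S\ \mathsf{call}(\ell)\ W_{s1}\ \mathsf{switch}(\ell)\ W_{s2}\ \mathsf{return}(\ell) & \text{if $s$ is inner and }\ell=|s|+1.
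\end{cases}
$$
The *duel* is $W=W_\varepsilon$. For an inner node $s$ and $\ell=|s|+1$, the definition of $J$ gives:

> **(∗)** A leaf $t$ extending $s1$ has $\ell\in J(t)$ only if it is fatal for $A$. A leaf $t$ extending $s2$ has $\ell\in J(t)$ only if it is fatal for $B$.

Let $U$ and $V$ be obtained from $W_{s1}$ and $W_{s2}$ by replacing blocks with arbitrary words over the blocks' own alphabets. All call, switch and return letters in $U$ and $V$ have levels greater than $\ell$. So these words affect a state parked at level $\ell$ only by possibly flipping its bit.

Say that side $\sigma$ *passes* a word if its run on that word goes from $\sigma^{\rm in}$ to $\sigma^{\rm out}$. The transition table gives four ways to pass
$$\mathsf{call}(\ell)\ U\ \mathsf{switch}(\ell)\ V\ \mathsf{return}(\ell).$$
Each route is named after the side and the tag at the call.

| Route | During $U$ | During $V$ |
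|---|---|---|
| $A$-low | parked, and $U$ flips $\ell$ | parked, and $V$ does not flip $\ell$ |
| $A$-high | passes $U$ | passes $V$ |
| $B$-low | parked, and $U$ does not flip $\ell$ | passes $V$ |
| $B$-high | passes $U$ | parked, and $V$ flips $\ell$ |

### The rejected word

Put
$$w=T\ \ \mathsf{wake}(1)\,W\ \ \mathsf{wake}(2)\,W\ \cdots\ \mathsf{wake}(k)\,W .$$

**Lemma 7.** $\mathcal U_k$ rejects $w$.

*Proof.* All blocks act as the identity. We claim that a run in $B^{\rm in}$ with a low tag dies on $W_s$ for every node $s\in 2^*$. If $s$ is a leaf, the run dies at $\mathsf{keep}_A$. Otherwise it is parked during $W_{s1}$ and enters $W_{s2}$ in mode $B^{\rm in}$ with the same tag. It then dies by induction from the leaf.

The run starting in $Z(v)$ stays asleep if $v>k$. If $v\le k$, it wakes in $B^{\rm in}$ with the low tag $v$ and dies in the next copy of $W$. ∎

Fix an accepting run of $\mathcal C$ on $w$. Lemma 6 assigns to each *occurrence* of a block a subgroup $H$ and words $z_h$. A *variant* of $w$, or of an occurrence of some $W_s$ in $w$, is obtained by replacing each block occurrence with one of its words $z_h$. The replacements are independent of each other. Each preserves the states of $\mathcal C$ at both ends of the block. Therefore
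$$\mathcal C\text{ accepts every variant of }w.\tag{1}$$

### Either side can win the duel

Say that side $\sigma$ *crosses* an occurrence of $W_s$ if the following holds. For every set $Y$ of at least $k$ tags, there are at least $k$ tags $\tau'$ such that some variant of the occurrence leads from $\sigma^{\rm in}$ with some tag in $Y$ to $\sigma^{\rm out}$ with tag $\tau'$.

The variant may depend on $\tau'$. Since variants of consecutive factors are chosen independently, such sets of reachable tags can be propagated from one factor to the next.

**Lemma 8.** Each side crosses each copy of $W$ in $w$.

*Proof.* Fix the copy and the side $\sigma$. Say that a node $s$ *leaks* if some leaf extending $s$, possibly $s$ itself, is fatal for $\sigma$ and has a replacement $z_h$ for its block that flips a level $\le|s|$.

The root does not leak. We prove by induction from the leaves that *if $s$ does not leak, then $\sigma$ crosses $W_s$*.

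A leaf fatal for $\sigma$ leaks, by (F). At any other leaf, $W_s$ is a flip block followed by $\mathsf{keep}_\sigma$, so $\sigma$ crosses it.

Let $s$ be an inner node that does not leak, and let $\ell=|s|+1$. Start with at least $k$ tags in mode $\sigma^{\rm in}$. By (S), after the initial block we can reach at least $k$ low tags and at least $k$ high tags. There are three cases.

1. *The child $s1$ leaks.* Since $s$ does not leak, the flipped level is $\ell$. By (∗), $\sigma=A$. Changing only the block responsible gives a variant $U$ of $W_{s1}$ that flips $\ell$. Leave $W_{s2}$ unchanged. All reachable low tags pass by route $A$-low.

2. *The child $s1$ does not leak, but $s2$ does.* Again the flipped level is $\ell$, and now (∗) gives $\sigma=B$. By induction $B$ crosses $W_{s1}$, so the high tags yield at least $k$ tags in mode $B^{\rm out}$. Choose a variant $V$ of $W_{s2}$ that flips $\ell$. All these tags complete route $B$-high.

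3. *Neither child leaks.* By induction $\sigma$ crosses both $W_{s1}$ and $W_{s2}$. If $\sigma=A$, send the high tags along route $A$-high. If $\sigma=B$, leave $W_{s1}$ unchanged and send the low tags along route $B$-low.

In each case at least $k$ tags are reachable in mode $\sigma^{\rm out}$ at the end of $W_s$. ∎

### Conclusion

Choose $v$ by (T) and start $\mathcal U_k$ in $Z(v)$. By varying the block $T$, we can give this run any tag. It sleeps until $\mathsf{wake}(v)$ and then enters $B^{\rm in}$.

By Lemma 8, at least $k$ tags are reachable in an out-mode after the next copy of $W$. Each later $\mathsf{wake}$ letter moves these states to $A^{\rm in}$, and Lemma 8 applies again. Hence some variant of $w$ leads to a final state of $\mathcal U_k$.

By (1), $\mathcal C$ also accepts this variant, a contradiction. Together with Lemma 5, this proves Theorem 1. ∎

## 5. Proof of Theorem 2

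Delete from $\mathcal U(D)$ the tags, the sleeping states, and the letters $\mathsf{swap}$, $\mathsf{turn}$ and $\mathsf{wake}$. Let $\mathsf{call}(\ell)$ choose nondeterministically between its two moves. Let $\mathcal N_\sigma(D)$ be the part on side $\sigma$, with initial state $\sigma^{\rm in}$ and final state $\sigma^{\rm out}$.

The check for $\mathsf{call}$ in Lemma 5 covered all combinations of moves, so compatibility is still preserved. The pair $A^{\rm in},B^{\rm in}$ is compatible and the pair $A^{\rm out},B^{\rm out}$ is not. Hence $\mathcal N_A(D)$ and $\mathcal N_B(D)$ have disjoint languages.

Take $D=[2k]$, so that each automaton has $8k+2$ states. Suppose that a UFA with $m$ states separates their languages, where $m^2+1<2^k$. Let $f(x)\in\{0,1\}$ be its number of accepting runs on $x$. Let $M(x)$ be the $m\times m$ matrix counting its paths labelled $x$. For fixed words $u,v$, the value $f(uxv)$ is a linear function of $M(x)$.

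**New blocks.** Let $J$ be a set of $k$ levels. For each $g\subseteq J$, let $y_g$ list the letters $\mathsf{flip}(\ell)$, $\ell\in g$, once each. The $2^k$ matrices $M(y_g)$ are affinely dependent in $\mathbb R^{m^2}$. So for some $g$,
$$M(y_g)=\sum_{h\ne g}\lambda_hM(y_h)\qquad\text{with}\qquad\sum_{h\ne g}\lambda_h=1 .$$
Redefine $F_J=y_gy_g$, which flips no level. For all $u,v$ we have
$$f(uF_Jv)=\sum_{h\ne g}\lambda_h\, f(u\,y_gy_h\,v).$$
The values of $f$ on the right cannot all equal $1-f(uF_Jv)$. This proves:

> **(F′)** In every context, $F_J$ can be replaced, without changing $f$, by a word over its alphabet that flips a nonempty subset of $J$.

Define $W_s$ as before, using these blocks and omitting $S$. All four routes remain available, now by nondeterministic choice.

**Claim.** Fix a side $\sigma$, a node $s$ and words $u,v$. By replacing blocks only at leaves fatal for $\sigma$, one can turn $W_s$ into a word $W'$ such that $f(uW'v)=f(uW_sv)$, and either $W'$ flips a level $\le|s|$ or $\sigma$ can pass $W'$.

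*Proof.* At a leaf fatal for $\sigma$, use (F′). At any other leaf, $\sigma$ passes $W_s$ itself.

Let $s$ be inner and $\ell=|s|+1$. Apply the induction hypothesis to $W_{s1}$ in its context, obtaining $U$.

* If $U$ flips a level $<\ell$, leave $W_{s2}$ unchanged. The first alternative holds.
* If $U$ flips $\ell$, then $\sigma=A$ by (∗). Leave $W_{s2}$ unchanged and use route $A$-low.

Otherwise $U$ flips no level $\le\ell$, and $\sigma$ can pass $U$. Apply the induction hypothesis to $W_{s2}$ in its new context, obtaining $V$.

* If $V$ flips a level $<\ell$, the first alternative holds.
* If $V$ flips $\ell$, then $\sigma=B$ by (∗). Use route $B$-high.
* Otherwise $\sigma$ can pass $V$. Use route $A$-high or $B$-low. ∎

At the root the first alternative is impossible. We thus obtain a word accepted by $\mathcal N_A$ and a word accepted by $\mathcal N_B$, and $f$ takes the value $f(W)$ on both. This contradicts separation and proves Theorem 2. ∎

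## 6. Proof of Theorem 3

As in [7], we take the disjunction of two copies of a language. The following general reduction uses a halving argument in the style of [1].

**Lemma 9.** Let $\emptyset\ne L\subseteq\Sigma^*$ and $\#\notin\Sigma$. If $L\#\Sigma^*\cup\Sigma^*\#L$ has a UFA $\mathcal M$ with $m$ states, then $\Sigma^*\setminus L$ has an NFA with $m^t$ states, where $t=\lfloor\log m\rfloor+1$.

*Proof.* For a state $q$, let $X_q$ be the set of $u\in\Sigma^*$ such that $u\#$ leads from an initial state to $q$. Let $Y_q$ be the set of $v\in\Sigma^*$ accepted from $q$. By unambiguity, distinct states $p,q$ satisfy $X_p\cap X_q=\emptyset$ or $Y_p\cap Y_q=\emptyset$.

Call a word *left-certified* if it lies in an intersection of $t$ sets $X_q$, repetitions allowed, that is disjoint from $L$. Define *right-certified* in the same way with the sets $Y_q$.

Let $u,v\notin L$. We show that $u$ is left-certified or $v$ is right-certified. Put
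$$P=\{p:v\in Y_p\},\qquad R=\{q:u\in X_q\}.$$
These sets are disjoint because $u\#v$ is rejected. The sets $X_p$ with $p\in P$ cover $L$, and so do the sets $Y_q$ with $q\in R$.

While $P$ and $R$ are both nonempty, repeat the following step.

* If at least half of the pairs $(p,q)\in P\times R$ have $X_p\cap X_q=\emptyset$, some $q\in R$ has this property with at least half of the $p\in P$. Record $X_q$ and delete those $p$.
* Otherwise some $p\in P$ has $Y_p\cap Y_q=\emptyset$ for at least half of the $q\in R$. Record $Y_p$ and delete those $q$.

Each kind of step occurs at most $t$ times. If $P$ becomes empty, the intersection of the recorded sets $X_q$ contains $u$ and misses $L$. If $R$ becomes empty, the intersection of the recorded sets $Y_p$ contains $v$ and misses $L$.

Since this holds for every pair $u,v\notin L$, either all words outside $L$ are left-certified or all are right-certified. In either case the $t$-fold product of $\mathcal M$, restricted to $\Sigma$ and with suitable initial and final tuples, recognizes $\Sigma^*\setminus L$. ∎

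Take $L=L(\mathcal U_k)$. Each of $L\#\Sigma_k^*$ and $\Sigma_k^*\#L$ has a UFA with one more state than $\mathcal U_k$. If their union has a UFA with $m$ states, then Lemma 9 and Theorem 1 give $(\log m+1)^2\ge k$. This proves Theorem 3. ∎

## 7. Fixed alphabets

A letter of $\Sigma_k$ has a name and at most two free parameters. Encode it by a binary word of fixed length $O(\log k)$. At each state $q$ of $\mathcal U_k$, attach a deterministic decoder that reads one codeword and performs the corresponding transition. Its internal states are not final, and invalid codewords kill the run.

If $q$ is parked or sleeping, the transition is determined by the name and by comparisons of the parameters with $O(1)$ numbers depending on $q$. These are its level or index, its tag $\tau$, the number $\tau-1$, and the ends of the parameter ranges. Reading the most significant bits first, this decoder needs $O(\log k)$ states.

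There are only $16k$ active states. Their decoders may store the first parameter in full, using $O(k\log k)$ states each.

The result is a binary UFA with $O(k^2\log k)$ states. An NFA for its complement yields an NFA of the same size for the complement of $L(\mathcal U_k)$, by reading whole codewords as letters. So it has at least $2^k$ states.

The same encoding gives Theorem 2 for binary NFAs with $O(k\log k)$ states, since reading codewords as letters preserves unambiguity. Applying Lemma 9 to the binary UFA gives Theorem 3 over three letters, with $O(k^2\log k)$ states.

## 8. Proof of Theorem 4

### Register automata

A register automaton over $(\mathbb Q,<)$ has finitely many control states and registers. As in [10], a letter is a name with a tuple of data values. Transitions and initial and final configurations are defined by quantifier-free order formulas. Guessing register values is allowed.

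The automaton $\mathcal U(\mathbb Q)$ is of this kind. It has two registers, one for the level or index and one for the tag. It is unambiguous by Lemma 5. On words over $\Sigma_k$ it agrees with $\mathcal U_k$, because runs starting in $Z(v)$ with $v\notin[4k]$ never wake. The automata $\mathcal N_A(\mathbb Q)$ and $\mathcal N_B(\mathbb Q)$ have one register each and disjoint languages.

Now restrict any automaton with $N$ control states and $r$ registers to letters with data in $[d]$. Identify two configurations if an automorphism of $(\mathbb Q,<)$ fixing $[d]$ pointwise maps one to the other. There are at most $N\,(r(2d+1))^r$ classes.

This equivalence is a bisimulation that respects initial and final configurations. So the quotient is an NFA accepting the same words over $[d]$. Every accepting run of the quotient lifts to an accepting run of the original, so the quotient of an unambiguous automaton is a UFA.

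A register automaton for the complement of $L(\mathcal U(\mathbb Q))$ would therefore give NFAs of size polynomial in $k$ for the complements of all $L(\mathcal U_k)$. This contradicts Theorem 1. In the same way, an unambiguous separator for $\mathcal N_A(\mathbb Q)$ and $\mathcal N_B(\mathbb Q)$ would contradict Theorem 2.

### Timed automata

We use timed automata on finite words, as defined in [10]. Data values are represented by fractional parts of timestamps, following Figueira, Hofman and Lasota [6]. We build a timed automaton $\mathcal T$ that simulates $\mathcal U(D)$ for the real interval $D=(0,1)$.

**Input format.** The input is divided into rounds. Round $j$ consists of events at times $j+d$ with $0<d<1$, each labelled by a subset of $\{1,2,3\}$. It ends with an event at time $j+1$ labelled by a letter name. The event whose label contains $i$ supplies the $i$-th parameter, namely $d$. One clock and the finite control check this format, including that each required parameter is supplied exactly once.

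Round 0 has the special name $\mathsf{start}$. In it, $\mathcal T$ chooses one event, at some time $d<1$, resets a clock there, and begins simulating from $Z(d)$ with tag $d$. This is its only nondeterministic choice.

**Simulation.** At the start of a round, a register holding $d$ is represented by a clock last reset at fractional time $d$ in the preceding round. During the round, $\mathcal T$ requires an event at which that clock equals 1, and resets it there. If there is no such event, the run dies. Three spare clocks are reset at the parameter events.

The finite control records the order, including ties, of these at most five events. This is the order type of the registers and parameters, and it determines the transition of $\mathcal U(D)$. Every new register value is an old register value or a parameter. So at the end of the round $\mathcal T$ performs the transition by updating, in its finite control, which clock represents which register. It accepts at the end of a round if the simulated state is final.

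Distinct accepting runs of $\mathcal T$ give distinct accepting runs of $\mathcal U(D)$ on the decoded word. Hence $\mathcal T$ is unambiguous.

**Lower bound.** Encode words over $\Sigma_k$ by placing, in every round $j\ge0$, events at all times $j+i/(4k+1)$ with $i\in[4k]$. On these encodings $\mathcal T$ agrees with $\mathcal U_k$.

Consider any timed automaton with $N$ locations, $r$ clocks, and constants bounded by an integer $K$. On these encodings its clock values are multiples of $1/(4k+1)$, and all values above $K$ are equivalent. Reading whole rounds as letters gives an NFA over $\Sigma_k$ with at most
$$N\,\bigl(K(4k+1)+2\bigr)^r$$
states. Its initial states are those reachable after round 0. As before, it is a UFA if the timed automaton is unambiguous.

This bound is polynomial in $k$. By Theorem 1, no timed automaton recognizes the complement of $L(\mathcal T)$, which proves (a).

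For (b), apply the same simulation to $\mathcal N_A(D)$ and $\mathcal N_B(D)$, with no choice in round 0. The two timed languages are disjoint, because accepted timed words decode to accepted words. An unambiguous separator would give UFAs of polynomial size, contradicting Theorem 2. ∎

## 9. What remains open

Theorem 1 rules out quasi-polynomial complementation, but the optimal exponent is only known to lie between $\Omega(\sqrt n)$ and $O(n)$. Our family cannot give much more, since tracking its $4k$ runs complements $\mathcal U_k$ with $2^{O(k\log k)}$ states.

The quasi-polynomial separation example in [7] consists of complementary languages, whereas those in Theorem 2 are only disjoint. We do not improve the bound for that special case.

Finally, our construction uses the order on levels. The complementation and separation conjectures for register automata with equality alone are not settled here.

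## References

1. A. Aho, J. Ullman, M. Yannakakis. On notions of information transfer in VLSI circuits. STOC 1983.
2. K. Balodis, S. Ben-David, M. Göös, S. Jain, R. Kothari. Unambiguous DNFs and Alon–Saks–Seymour. FOCS 2021.
3. M. Bojańczyk, J. Fijalkow, B. Klin, J. Moerman. Orbit-finite-dimensional vector spaces and weighted register automata. TheoretiCS, 2024. arXiv:2104.02438.
4. T. Colcombet. Unambiguity in automata theory. DCFS 2015.
5. Dagstuhl Seminar *Unambiguity in Automata Theory*, 2021.
6. D. Figueira, P. Hofman, S. Lasota. Relating timed and register automata. arXiv:1011.6432.
7. M. Göös, S. Kiefer, W. Yuan. Lower bounds for unambiguous automata via communication complexity. ICALP 2022. arXiv:2109.09155.
8. *Regularity as seen by Alice and Bob.* arXiv:2607.13782, 2026.
9. E. Indzhev, S. Kiefer. On complementing unambiguous automata and graphs with many cliques and cocliques. arXiv:2105.07470.
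10. R. Iosif, X. Xu. First order alternation. arXiv, November 2018.
11. J. Jirásek, G. Jirásková, J. Šebej. Operations on unambiguous finite automata. Int. J. Found. Comput. Sci. 29(5), 2018.
12. A. Mottet, K. Quaas. The containment problem for unambiguous register automata. arXiv:1809.08985.
13. C. Pabbaraju. Optimal unambiguous DNFs and Alon–Saks–Seymour. arXiv:2608.02533, 2026.
14. M. Raskin. A superpolynomial lower bound for the size of non-deterministic complement of an unambiguous automaton. ICALP 2018.
15. *Scoped MSO, register automata, and expressions: equivalence over data words.* arXiv:2602.13120, 2026.
16. M. Yannakakis. Expressing combinatorial optimization problems by linear programs. J. Comput. Syst. Sci. 43, 1991.
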